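\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}

\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ca}{ca}

\begin{document}

\title[Interaction of a Newtonian fluid with a Helfrich shell]{Global weak solutions for a Newtonian fluid interacting with an inextensible Helfrich shell under unrestricted deformations}
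\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a three-dimensional incompressible Navier--Stokes fluid containing a closed, locally inextensible elastic shell of spherical topology, i.\,e.\ a vesicle. The shell carries the geometrically exact bending energy and may deform in every direction. It is neither damped nor regularised. For data of arbitrary finite energy we prove that a weak solution exists as long as the shell stays away from self-intersection, in the sense that its chord-arc constant remains bounded. If the initial energy is below $8\pi$, this is the case for all times.

{\it 2020MSC}: 35Q30, 74F10, 76D05, 53E40
\end{abstract}

\maketitle

\section{Introduction}

Thin elastic structures in a viscous fluid, such as vesicles or red blood cells, travel, rotate and change their shape by large amounts. Their basic model is a closed surface which is carried along by the fluid, cannot change its area locally, and resists bending through the energy of Canham and Helfrich (see \cite{Helf,Len1}).

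The theory of weak solutions for shells in a three-dimensional fluid has been developed under the assumption that the shell is a graph over a fixed surface. Plates are treated in \cite{CDEG,Gr} and linearised Koiter shells in \cite{LR}. Eberlein and R\r{u}\v{z}i\v{c}ka \cite{ER} added in- and outflow regions, and Muha and Schwarzacher \cite{MS} reached the non-linear Koiter energy by extracting additional regularity of the shell from the viscosity of the fluid. In all these works the displacement is a scalar function, and the solution ends when this description breaks down. Unrestricted deformations were obtained for beams \cite{KSS} and for viscoelastic bulk solids \cite{BKS}, where the energy controls the deformation in $C^1$. The bending energy of a surface gives no such control. It is scaling invariant, so that curvature may concentrate, and the bending stress is quadratic in the curvature, so that it does not pass to weak limits.

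For sharp interfaces with this energy, local-in-time well-posedness is known for an extensible shell containing a Navier--Stokes fluid \cite{CCS}, for vesicles in a Stokes fluid \cite{KoL}, and for membranes without a bulk fluid \cite{ALP}. In a Stokes fluid, local minimisers are stable \cite{Len2}. Lengeler \cite{Len1} points out concentration of energy and self-contact as the obstacles to a global theory. Global weak solutions are known for phase-field approximations \cite{DLL}. For the related problem of a sharp interface with surface tension, the global solutions of \cite{Abels} involve a varifold which may differ from the interface.

The present paper proves the counterpart of the existence theorems of \cite{LR,ER} for the Navier--Stokes vesicle system. There is no reference surface, linearisation, regularising term or defect measure in the result, and the data may be large. Below the energy $8\pi$ we also exclude self-intersection. To our knowledge this is the first large-data existence result of Leray type for this system. The main new ingredient is an a priori estimate for the curvature in $L^4_tL^p_x$ with some $p>2$, which is above the scaling of the energy. As in \cite{MS}, its source is the viscosity of the fluid. From geometric analysis we borrow the blow-up method and the removability theorem of Kuwert and Sch\"atzle \cite{KS1,KS2}, and Bryant's classification of Willmore spheres \cite{Bry}.

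The paper is organised as follows. In the remainder of this Section we state the problem and explain the estimates. Section \ref{sec:surf} contains the geometric framework. In particular, we analyse the bending force on small scales in Subsection \ref{sub:force} and construct a divergence-free extension operator in Subsection \ref{sub:ext}. In Section \ref{sec:main} we formulate the main result, Theorem \ref{thm:main}, and prove it by means of a regularised problem, a compactness estimate and a limiting process. A lemma on conformal parametrisations is proved in the Appendix.

\subsection{Helfrich's energy and statement of the problem}
Let $\Gamma=\partial\Omega$ be an embedded sphere in $\R^3$ with interior $\Omega$ and outer normal $\nu$. We write $P=Id-\nu\otimes\nu$, $A=\nabla_\Gamma\nu$, $H=\operatorname{tr}A$ and $\Div_\Gamma\varphi=P:\nabla\varphi$, so that
\begin{equation}\label{eq:parts}
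\int_\Gamma f\Div_\Gamma\varphi\,dA=\int_\Gamma(fH\nu-\nabla_\Gamma f)\cdot\varphi\,dA .
\end{equation}
For $\varphi\in H^1(\R^3)$ the left-hand side is defined by the right-hand side. For $f=1$ we denote it by $\Lambda_\Gamma(\varphi)$. Helfrich's energy without spontaneous curvature is the Willmore functional
\[
W(\Gamma)=\frac14\int_\Gamma H^2\,dA=\frac14\int_\Gamma|A|^2\,dA+2\pi .
\]
Under the deformation $x+t\varphi(x)$ the derivative of $H$ is $-\nu\cdot(P:\nabla^2)\varphi+(H\nu\otimes\nu-2A):\nabla\varphi$. Hence the first variation of $W$ is
\begin{equation}\label{eq:dW}
\delta W_\Gamma(\varphi)=\int_\Gamma-\tfrac12H\nu\cdot(P:\nabla^2)\varphi+\big(\tfrac14H^2P+\tfrac12H^2\nu\otimes\nu-HA\big):\nabla\varphi\;dA .
\end{equation}
For smooth $\Gamma$ this equals $\int_\Gamma\cW\,\varphi\cdot\nu\,dA$, where $\cW=-\frac12(\Delta_\Gamma H+|A|^2H-\frac12H^3)$.

The fluid fills $\R^3$ and has constant density. Its viscosity $\mu$ takes a positive constant value in $\Omega(t)$ and a possibly different one outside. With the stress $\mathbf T=2\mu\,\mathbf Du-\varpi\,Id$, where $\mathbf Du$ is the symmetric gradient and $\varpi$ the pressure, the system reads
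\begin{equation}\label{eq:system}
\begin{aligned}
\partial_tu+(u\cdot\nabla)u=\Div\mathbf T,\qquad\Div u&=0&&\text{in }\R^3\setminus\Gamma(t),\\
[u]=0,\qquad V=u\cdot\nu,\qquad\Div_\Gamma u&=0&&\text{on }\Gamma(t),\\
[\mathbf T]\nu&=\cW\nu+qH\nu-\nabla_\Gamma q&&\text{on }\Gamma(t),\\
u(0)=u_0,\qquad\Gamma(0)&=\Gamma_0 .
\end{aligned}
\end{equation}
Here $V$ is the normal velocity, $[\,\cdot\,]$ is the outer minus the inner trace, and the tension $q$ is the Lagrange multiplier of the constraint $\Div_\Gamma u=0$. The units are chosen such that the density and the coefficient of $W$ equal one, and $|\Gamma_0|=4\pi$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and the norm of $L^2(\R^3)$, and $\chi$ for the characteristic function of $\Omega$.

\subsection{Formal a priori estimates}
Smooth solutions conserve $|\Gamma(t)|$ and $|\Omega(t)|$. Testing with $u$ and using \eqref{eq:parts}, we find for $E(u,\Gamma):=\frac12\|u\|^2+W(\Gamma)$ that
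\begin{equation}\label{eq:energy}
E(u(t),\Gamma(t))+\int_0^t\!\int_{\R^3}2\mu|\mathbf Du|^2\,dx\,ds\le E(u_0,\Gamma_0),
\end{equation}
in fact with equality. This bounds the stress in \eqref{eq:dW} only in $L^1$. Since $\partial_tu$ and $q$ are not controlled at any fixed time, the equation gives no elliptic estimate for $\Gamma(t)$. We can only expect to control time averages of $\delta W$.

We therefore test at each length $r$ with a field which is held fixed over a time slightly shorter than $r^2$. During this time the shell moves little compared with $r$, and the average of $\delta W$ is smaller than its natural size by a power of $r$. This has two consequences. Let $a(t)=\|A\|_{L^p(\Gamma(t))}^2$, let $N(t)$ be a certain stronger quantity with the same scaling, and let $\cM$ be the maximal operator in time. Since $\delta W$ is weakly continuous up to terms quadratic in $A$, we obtain
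\[
N\le C\,(\cM a+e),
\]
where $e\in L^2(0,T)$ is controlled by the dissipation. Since no non-flat embedded plane is a Willmore surface, we also obtain, for every $K\geq1$,
\[
a\le K^{-1}\cM N+C_K\,e .
\]
The maximal theorem then bounds $N$ in $L^2(0,T)$. Proposition \ref{prop:key} carries this out for the approximate solutions.

\section{Moving surfaces}\label{sec:surf}

\begin{definition}
An \emph{admissible surface} is the image $\Gamma$ of a conformal bi-Lipschitz embedding $X\in W^{2,2}(S^2;\R^3)$. Its \emph{chord-arc constant} is
\[
\ca(\Gamma):=\sup_{x\ne y\in\Gamma}\frac{\dist_\Gamma(x,y)}{|x-y|},
\]
where $\dist_\Gamma$ is the intrinsic distance.
\end{definition}

Smooth embedded spheres are admissible. On an admissible surface we have $A\in L^2$, Gauss' theorem and \eqref{eq:parts} hold, and \eqref{eq:dW} is meaningful. We recall from \cite{MSv,Hel,KL} the following facts on a conformal $W^{2,2}$-immersion of a disc with metric $e^{2v}|dz|^2$ and Gauss curvature $G$. The function $v$ is continuous and $-\Delta v=Ge^{2v}$. If $\int|A|^2dA$ is small, then
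\begin{equation}\label{eq:helein}
\|v-v_0\|_{L^\infty}\le C\int|A|^2\,dA\quad\text{for some harmonic function }v_0 .
\end{equation}
The next Lemma is proved in the Appendix.

\begin{lemma}\label{lem:param}
Let $\Gamma$ be admissible with $W(\Gamma)\le E$, $\ca(\Gamma)\le L$ and $2\pi\le|\Gamma|\le8\pi$. Then $X$ can be chosen such that its bi-Lipschitz constant and $\|\nabla X\|_{W^{1,2}}$ are bounded in terms of $E$ and $L$.
\end{lemma}

For $E,L<\infty$ and $\iota<1$ let $\cS=\cS(E,L,\iota)$ be the set of smooth embedded spheres with
\[
W(\Gamma)\le E,\qquad\ca(\Gamma)\le L,\qquad2\pi\le|\Gamma|\le8\pi,\qquad6\sqrt\pi\,|\Omega|\le\iota\,|\Gamma|^{3/2}.
\]
The last condition keeps $\Gamma$ away from round spheres and is needed only in Lemma \ref{lem:zeta}. In this Section, constants may depend on $E,L,\iota$. A \emph{rescaled surface} is a set $\Sigma=(\Gamma-x)/r$ with $\Gamma\in\cS$, $x\in\R^3$ and $0<r\le1$. By Lemma \ref{lem:param} we have $c\varrho^2\le|\Sigma\cap B_\varrho(y)|\le C\varrho^2$ for $y\in\Sigma$ and $\varrho\le1/r$. Moreover, the inequalities of Morrey and Poincar\'e carry over from spherical caps to $\Sigma$ with uniform constants, the latter with an enlarged ball on the right-hand side. The upper area bound and \cite{MZ}, applied to $|v|^2$, give
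\begin{equation}\label{eq:trace}
\|v\|_{L^2(\Gamma)}^2\le C\|v\|\,\|\nabla v\|,\qquad v\in H^1(\R^3).
\end{equation}
We write $\Gamma_n\to\Gamma$ if $\chi_{\Omega_n}\to\chi_\Omega$ in $L^1(\R^3)$.

\begin{lemma}\label{lem:comp}
\begin{enumerate}[label=\alph*)]
\item A sequence in $\cS$ which stays in a fixed ball has a subsequence converging to an admissible surface $\Gamma$ with $\ca(\Gamma)\le C$. If $\cS\ni\Gamma_n\to\Gamma$, then $W(\Gamma)\le\liminf W(\Gamma_n)$, and for continuous $g$ the integrals $\int_{\Gamma_n}g(x,\nu)\,dA$ and $\int_{\Gamma_n}g(x,\nu)A\,dA$ converge to those over $\Gamma$.
\item There is $\eps_0=\eps_0(E,L)>0$ such that $\cS\ni\Gamma_n\to\Gamma$ and $\limsup W(\Gamma_n)\le W(\Gamma)+\eps_0$ imply $\limsup\ca(\Gamma_n)\le2\ca(\Gamma)$.
\item Every admissible $\Gamma$ of area $4\pi$ is the limit of smooth embedded spheres $\Gamma_n$ with $W(\Gamma_n)\to W(\Gamma)$, $|\Gamma_n|\to|\Gamma|$ and $\limsup\ca(\Gamma_n)\le2\ca(\Gamma)$.
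\end{enumerate}
\end{lemma}

\begin{proof}
a) For a subsequence, the maps $X_n$ from Lemma \ref{lem:param} converge weakly in $W^{2,2}$ and strongly in every $W^{1,s}$, $s<\infty$, to a conformal bi-Lipschitz map $X$. The limit of $\chi_{\Omega_n}$ is locally constant off $\Gamma=X(S^2)$, vanishes near infinity and has gradient $-\nu\,dA$. Hence it equals $\chi_\Omega$, and it determines $\Gamma$. The remaining claims follow from the convergence of $X_n$.

b) Let $e^{2U_n}$ be the conformal factor. Then $F_n=e^{-U_n}\Delta X_n$ converges weakly in $L^2$ to $F=e^{-U}\Delta X$, and $\|F_n\|_{L^2}^2=4W(\Gamma_n)$. Thus $\limsup\|F_n-F\|_{L^2}^2\le4\eps_0$. Let $X_n(a_n)$, $X_n(b_n)$ nearly realise $\ca(\Gamma_n)$, with $a_n\to a$ and $b_n\to b$.

If $a\ne b$, we take a smooth, nearly shortest curve from $a$ to $b$ for the continuous metric of $X$. Fubini's theorem, applied to its small rotations, and the uniform Lipschitz bound give $\limsup\ca(\Gamma_n)\le\ca(\Gamma)$.

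If $a=b$, we dilate domain and target by $|a_n-b_n|^{-1}$ in stereographic coordinates. The resulting maps $Y_n$ converge in $W^{1,2}_{loc}(\R^2)$ to a map $Y$ with $\nabla^2Y\in L^2$ and $\|\nabla^2Y\|_{L^2}^2=\|\Delta Y\|_{L^2}^2\le C\eps_0$. By the theorems of Poincar\'e and Fubini, the segment between the two points can be shifted by at most $\eps_0^{1/4}$ such that on it $\nabla Y_n$ is $C\eps_0^{1/4}$-close in $L^1$ to a constant. So the intrinsic distance exceeds the Euclidean one by at most $C\eps_0^{1/4}$. The latter is at least $c$, and the quotient is at most $2$ for small $\eps_0$.

c) We use the argument of Schoen and Uhlenbeck (cf.\ \cite{KL}). Let $X_\eps$ be a mollification of $X$. We have $|X_\eps-X|\le C\eps$. Since $\nabla X\in W^{1,2}$ has vanishing mean oscillation, on each cap of radius $R\eps$, with $R$ fixed, $\nabla X_\eps$ is uniformly close to a constant conformal matrix of size comparable to one. Thus the $X_\eps$ are uniformly bi-Lipschitz. They converge in $W^{2,2}$, so energy and area converge, and b) applies.
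\end{proof}

\begin{lemma}\label{lem:8pi}
Smooth embedded spheres with $W(\Gamma)\le8\pi-\delta$ satisfy $\ca(\Gamma)\le C(\delta)$.
\end{lemma}

\begin{proof}
Let $|\Gamma|=4\pi$. By \cite[Theorem 1.2]{LS} there is a conformal parametrisation with $\|U\|_{L^\infty}+\|\nabla X\|_{W^{1,2}}\le C(\delta)$. The monotonicity formula \cite[Appendix]{KS2} gives, for all balls,
\begin{equation}\label{eq:mono}
r^{-2}|\Gamma\cap B_r|\le\frac14W(\Gamma)+\frac1{2r}\int_{\Gamma\cap B_r}|H|\,dA ,
\end{equation}
and in particular $|\Gamma\cap B_r|\le Cr^2$. If the claim fails, there are such maps $X_n$ and points with $X_n(a_n)=0$ and $|X_n(b_n)|/|a_n-b_n|\to0$. By the pigeonhole principle we find $r_n$ with $|X_n(b_n)|\ll r_n\ll|a_n-b_n|$ such that the integral of $H^2$ over $B_{Rr_n}\setminus B_{r_n/R}$ tends to zero for each $R$. On $\Gamma_n/r_n$ we then have $\int_{B_R}|H|\to0$. Hence the blow-ups of $X_n$ at $a_n$ and at $b_n$ on the scale $r_n$ converge to harmonic, Lipschitz, conformal immersions of $\R^2$, i.\,e.\ to planes through the origin. They come from disjoint parts of $\Gamma_n$, so \eqref{eq:mono} yields $2\pi\le2\pi-\delta/4$, which is absurd.
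\end{proof}

A \emph{blow-up} is a limit of rescaled surfaces $(\Gamma_n-x_n)/r_n$ with $x_n\in\Gamma_n$ and $r_n\to0$. By Lemma \ref{lem:param} it is the image of a conformal bi-Lipschitz map $Y:\R^2\to\R^3$ with $\nabla^2Y\in L^2$.

\begin{lemma}\label{lem:liou}
A smooth blow-up $\Sigma$ with $\cW=0$ is a plane. The Willmore flow $V=-\cW$ does not become singular as long as it stays in $\cS$.
\end{lemma}

\begin{proof}
The limits of $Y(R\,\cdot)/R$ for $R\to\infty$ are harmonic, Lipschitz and conformal, hence linear. So $\Sigma$ has density one at infinity. An inversion at a point off $\Sigma$ produces an embedded topological sphere with $A\in L^2$, which is a Willmore surface apart from one point of density one. Such a surface is smooth by \cite[Section 4]{KS2}. By \cite{Bry}, a Willmore sphere is either round or the inversion of a minimal surface with at least four ends, and in the second case it is not embedded. Thus $\Sigma$ is a plane.

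If the Willmore flow becomes singular in finite time, suitable rescalings with $r_n\to0$ converge locally smoothly to a Willmore surface with $A\not\equiv0$ \cite[Section 4]{KS1}. In $\cS$ this contradicts the first claim.
\end{proof}

For $\Gamma,\Gamma'\in\cS$ let $\cL(\Gamma,\Gamma')$ be the infimum of $\int\|V\|_{L^2(\Gamma_s)}\,ds$ over all piecewise smooth paths $(\Gamma_s)$ in $\cS$ from $\Gamma$ to $\Gamma'$. Note that $|(\Omega\triangle\Omega')\cap B|\le\int\!\int_{\Gamma_s\cap B}|V|\,dA\,ds$ for each ball $B$. A smooth function $g$ on $\R^3\times S^2$ is always evaluated on $\Gamma$ at $(x,\nu(x))$. An example is $\Div_\Gamma\varphi$. We set
\[
\|g\|_*:=\sup_x\|g(x,\cdot)\|_{C^2(S^2)}+\sup_{\Gamma\in\cS}\Big(\int_\Gamma\|\nabla_xg(x,\cdot)\|_{C^1(S^2)}^2\,dA\Big)^{1/2}.
\]
Along normal trajectories we have $\dot\nu=-\nabla_\Gamma V$, and the area element has derivative $HV\,dA$. If $f$ is constant along these trajectories, one integration by parts therefore gives
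\begin{equation}\label{eq:deriv}
\Big|\frac d{ds}\int_{\Gamma_s}gf\,dA\Big|\le C\|g\|_*\|f\|_{W^{1,\infty}(\Gamma_s)}\|V\|_{L^2(\Gamma_s)} .
\end{equation}

\subsection{The bending force on small scales}\label{sub:force}
We fix the exponents
\[
\gamma=\tfrac1{54},\qquad\beta=\tfrac\gamma8,\qquad\sigma=\tfrac\beta2,\qquad\alpha=\tfrac{3\sigma}2,\qquad p=\tfrac2{1-\sigma}\in(2,4).
\]
For $\psi\in C_0^\infty(\R^3;\R^3)$ and $0<r\le1$ let $|\psi|_r:=\|r^{-2}\psi(r\,\cdot)\|_{H^7(\R^3)}$. Since $\sum_{z\in\Z^3}\|\varphi\|_{C^4(B_1(z))}^2\le C\|\varphi\|_{H^6}^2$, scaling shows that for $|\psi|_r\le1$ and $\Gamma\in\cS$ the field $\varphi=\curl\psi$ satisfies
\begin{equation}\label{eq:test}
\begin{gathered}
|\delta W_\Gamma(\varphi)|+\|\Div_\Gamma\varphi\|_*\le C,\qquad\|\nabla\varphi\|_{L^3(\Gamma)}\le Cr^{2/3},\\
\|\varphi\|_{L^2(\Gamma)}+|\Lambda_\Gamma(\varphi)|\le Cr^2,\qquad\|\varphi\|+r\|\nabla\varphi\|\le Cr^{5/2}.
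\end{gathered}
\end{equation}
We measure the regularity of $\Gamma\in\cS$ by the finite quantities
\[
a(\Gamma):=\|A\|_{L^p(\Gamma)}^2,\qquad N(\Gamma):=a(\Gamma)+\sup_{0<r\le1}\ \sup_{|\psi|_r\le1}r^{-\beta}|\delta W_\Gamma(\curl\psi)| .
\]
Note that $\|A\|_{L^p(\Gamma/r)}^2=r^\beta a(\Gamma)$. The first Lemma says that $\delta W$ is weakly continuous up to quadratic terms.

\begin{lemma}\label{lem:two}
For $\Gamma,\Gamma'\in\cS$ and $\varphi=\curl\psi$ with $|\psi|_r\le1$ we have
\[
|\delta W_\Gamma(\varphi)-\delta W_{\Gamma'}(\varphi)|\le Cr^\beta\big(a(\Gamma)+a(\Gamma')\big)+Cr^{-2}\cL(\Gamma,\Gamma').
\]
\end{lemma}

\begin{proof}
We dilate by $1/r$ and keep the notation. We claim that, with a fixed large $R$, every $\varphi$ supported in $B_1(z)$ with $\|\varphi\|_{C^4}\le1$ satisfies $|\delta W_\Gamma(\varphi)-\delta W_{\Gamma'}(\varphi)|\le CE_z$, where
\[
E_z:=\int_{\Gamma\cap B_R(z)}|A|^2dA+\int_{\Gamma'\cap B_R(z)}|A|^2dA+|(\Omega\triangle\Omega')\cap B_R(z)|\le C.
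\]
We may assume that $\Gamma$ meets $B_1(z)$. By Poincar\'e's inequality there are unit vectors $e,e'$ such that the integrals of $|\nu-e|^2$ over $\Gamma\cap B_3(z)$ and of $|\nu-e'|^2$ over $\Gamma'\cap B_3(z)$ are at most $CE_z$. Let $0\le\eta\in C_0^\infty(B_3(z))$ equal one on $B_2(z)$, and let $m=\int_\Gamma\eta\ge c$, $m'=\int_{\Gamma'}\eta$. Gauss' theorem gives $|\int_\Gamma\eta\nu-\int_{\Gamma'}\eta\nu|\le CE_z$. Hence $m|e-e'|\le2|me-m'e'|\le C\sqrt{E_z}$, and we may take $e'=e$.

Set $P_e=Id-e\otimes e$ and $T=\frac12e\cdot(P_e:\nabla^2)\varphi$. We have $Pe+P_e\nu=\frac12|\nu-e|^2(e+\nu)$. Up to errors $O(E_z)$, \eqref{eq:dW} and \eqref{eq:parts} therefore give
\[
\delta W_\Gamma(\varphi)\approx-\int_\Gamma H\nu\cdot e\,T\,dA=-\int_\Gamma Pe\cdot\nabla T\,dA\approx\int_\Gamma\nu\cdot P_e\nabla T\,dA=\int_\Omega P_e:\nabla^2T\,dx .
\]
The same holds for $\Gamma'$, which proves the claim.

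A partition of unity and the Cauchy--Schwarz inequality now bound the difference in the Lemma by $C(\sum_{z\in\Z^3}E_z^2)^{1/2}$. Since $2<p<4$, the curvature terms contribute at most $C\|A\|_{L^p}^2$. The volume terms contribute at most $C\int\|V\|_{L^2}ds$. It remains to scale back.
\end{proof}

We call a rescaled surface $\Sigma=(\Gamma-x)/r$ \emph{$K$-regular} if $r^\beta N(\Gamma)\le K$. In this case
\begin{equation}\label{eq:Kreg}
\|A\|_{L^p(\Sigma)}^2\le K,\qquad|\delta W_\Sigma(\curl\psi)|\le K\varrho^\beta|\psi|_\varrho\quad(0<\varrho\le1).
\end{equation}
Let $D_\varrho\subset\R^2$ be the disc of radius $\varrho$ about the origin.

\begin{lemma}\label{lem:reg}
For each $K$ there are $r_0>0$ and $C_K$ with the following property. Let $\Sigma$ be $K$-regular and $x\in\Sigma$. In coordinates centred at $x$ with $\nu(x)=e_3$, the set $\Sigma\cap(D_{r_0}\times(-r_0,r_0))$ is the graph of a function $f_x$ with $|\nabla f_x|\le\frac14$. Moreover, for each $r_0/2$-separated set $Z\subset\Sigma$,
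\[
\sum_{x\in Z}\|f_x\|_{H^{2+\alpha}(D_{r_0})}^p\le C_K .
\]
\end{lemma}

\begin{proof}
After a further dilation we may assume that $K$ is small, and we prove the claim with $r_0=1$. By Morrey's inequality $|\nu-e_3|\le C\sqrt K$ in $B_6(x)$. So $\chi$ is monotone there along a wide cone of directions, and in $D_4\times(-4,4)$ the surface is a single graph with $|\nabla f|\le\frac14$. We have $\|f\|_{W^{2,p}(D_4)}\le Ca_x$, where $a_x:=\|A\|_{L^p(B_6(x))}\le\sqrt K$.

Let $\kappa_j(x)$ be the supremum of $|\delta W_\Sigma(\curl\psi)|$ over all $\psi\in C_0^\infty(B_6(x))$ with $|\psi|_{2^{-j}}\le1$. We insert linear combinations of nearly optimal fields in \eqref{eq:Kreg}. Since the balls have bounded overlap, we get $\sum_{x\in Z}\kappa_j(x)^2\le C4^{-j\beta}$. As $\alpha<\beta$, the numbers $\kappa_x^2:=\sum_{j\ge0}4^{j\alpha}\kappa_j(x)^2$ have a bounded sum. It thus suffices to show
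\begin{equation}\label{eq:local}
\|f\|_{H^{2+\alpha}(D_1)}\le C(a_x+\kappa_x).
\end{equation}
With $a_{ij}=\delta_{ij}-\partial_if\,\partial_jf/(1+|\nabla f|^2)$, the mean curvature and the vertical variation of $W$ are given by
\begin{equation}\label{eq:graph}
\begin{aligned}
a_{ij}\partial_{ij}f&=-H\sqrt{1+|\nabla f|^2},\\
\cF(\theta):=\delta W_\Sigma(\theta e_3)&=\int_{D_4}-\tfrac12Ha_{ij}\partial_{ij}\theta+b\cdot\nabla\theta\,dx',\qquad\theta\in C_0^\infty(D_4).
\end{aligned}
\end{equation}
Here $b$ is quadratic in $\nabla^2f$ with coefficients depending smoothly on $\nabla f$. In particular $\|\cF\|_{H^{-2}}\le Ca_x$.

Let $\Theta\in C_0^\infty(D_3)$ have the Littlewood--Paley decomposition $\sum_{j\ge0}\Theta_j$. Let $\eta\in C_0^\infty(D_{7/2})$ equal one on $D_3$, and let $\omega\in C_0^\infty(-2,2)$ equal one on $[-1,1]$. We mollify a Lipschitz extension of $f$ on the scale $2^{-j}$ to obtain $f_j$, and set
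\[
\psi_j(x',x_3):=\eta(x')\Theta_j(x')\,\omega\big(2^j(x_3-f_j(x'))\big)\,e_2 .
\]
Then $\curl\psi_j=\partial_1(\eta\Theta_j)e_3$ near the graph, and $|\psi_j|_{2^{-j}}\le C2^{3j}\|\Theta_j\|_{L^2}$. Summation yields $|\cF(\partial_1\Theta)|\le C\kappa_x\|\Theta\|_{H^{3-\alpha}}$. With $-e_1$ in place of $e_2$ we get the same for $\partial_2\Theta$. Hence $\cF$ is bounded by $C(a_x+\kappa_x)$ in $H^{\alpha-2}_{loc}(D_3)$. So is $\Div b$, because $L^{p/2}(\R^2)\hookrightarrow H^{\beta-1}(\R^2)$.

Now let $\eta_1\in C_0^\infty(D_3)$ equal one on $D_2$, and set $v=\eta_1H$ and $m_{ij}=\eta(\delta_{ij}-a_{ij})$. The commutators with $\eta_1$ are bounded by $Ca_x$ in $H^{-1}$, so
\[
\|(1-\Delta)v+\partial_{ij}(m_{ij}v)\|_{H^{\alpha-2}(\R^2)}\le C(a_x+\kappa_x).
\]
Since $\|m_{ij}\|_{W^{1,p}}\le CK$, multiplication by $m_{ij}$ has norm at most $CK$ on $L^2$ and on $H^1$, hence on $H^\alpha$. As $v$ is smooth we can absorb this term, and obtain $\|v\|_{H^\alpha}\le C(a_x+\kappa_x)$. The same argument for the first equation in \eqref{eq:graph} gives \eqref{eq:local}.
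\end{proof}

\begin{remark}\label{rem:strong}
The embedding $H^{2+\alpha}(D_{r_0})\hookrightarrow W^{2,p}(D_{r_0})$ is compact, since $\alpha>\sigma$. Thus a sequence of $K$-regular surfaces has a subsequence which converges locally, as graphs and strongly in $W^{2,p}$, to a possibly empty surface $\Sigma$. This surface is determined by the $L^1_{loc}$-limit of the characteristic functions, and $\delta W_{\Sigma_n}(\varphi)\to\delta W_\Sigma(\varphi)$ for all $\varphi\in C_0^2(\R^3)$.
\end{remark}

Next we show that a concentration of curvature exerts a force of order one, and that this force persists under small motions.

\begin{lemma}\label{lem:force}
For each $K\ge1$ there are $c_K,r_K\in(0,1)$, and for each $K'\ge1$ there is $\vartheta=\vartheta(K,K')>0$, such that the following holds. Let $\Gamma\in\cS$ satisfy $N(\Gamma)\le Ka(\Gamma)$ and $r:=a(\Gamma)^{-1/\beta}\le r_K$. Then there is $\psi$ with $|\psi|_r\le1$ such that $\delta W_\Gamma(\curl\psi)\ge2c_K$, and $\delta W_{\Gamma'}(\curl\psi)\ge c_K$ for all $\Gamma'\in\cS$ with
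\[
N(\Gamma')\le K'a(\Gamma),\qquad\cL(\Gamma,\Gamma')\le\vartheta r^2 .
\]
\end{lemma}

\begin{proof}
We first show that the inequality for $\Gamma$ can be achieved with $\psi$ supported in a ball of radius $R_Kr$. Otherwise there are $K$-regular surfaces $\Sigma_n=\Gamma_n/r_n$ with $r_n\to0$ and $\|A\|_{L^p(\Sigma_n)}=1$, such that $|\delta W_{\Sigma_n}(\curl\psi)|\le|\psi|_1/n$ for all $\psi$ supported in any ball of radius $n$. Let $Z$ be a maximal $r_0/2$-separated subset of $\Sigma_n$. On $D_{r_0}$ we have
\[
\|\nabla^2f_x\|_{L^p}\le C\|\nabla^2f_x\|_{L^2}^{1/3}\|f_x\|_{H^{2+\alpha}}^{2/3}.
\]
H\"older's inequality and Lemma \ref{lem:reg} give $\sum_{x\in Z}\|\nabla^2f_x\|_{L^2}^p\ge c$. Since $p>2$ and $\sum_{x\in Z}\|\nabla^2f_x\|_{L^2}^2\le C$, one of the terms is bounded from below. We move the corresponding point to the origin. By Remark \ref{rem:strong} we obtain a blow-up $\Sigma$ with $0\ne A\in L^p(\Sigma)$ and $\delta W_\Sigma(\curl\psi)=0$ for all $\psi$.

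As in the preceding proof, this means that the distribution $\cF$ in \eqref{eq:graph} is constant in each graph patch. It follows that $\Sigma$ is smooth. Indeed, let $f\in W^{2,s}_{loc}$ with $s>2$. Then $\partial_{ij}(a_{ij}H)\in W^{-1,s/2}_{loc}$. After localising to a small disc and rescaling, $v\mapsto v+(1-\Delta)^{-1}\partial_{ij}(m_{ij}v)$ is invertible on $L^{s/2}$ and on $W^{1,s/2}$, so that $H\in W^{1,s/2}_{loc}$. For $s<4$ this improves $s$ to $2s/(4-s)$. After finitely many steps $H$ is H\"older continuous, and Schauder theory applies.

Thus $\cW$ equals a constant $\lambda$ on the connected surface $\Sigma$. In every patch $|\lambda|\le C\|\cF\|_{H^{-2}}\le Ca_x$, and $a_x\to0$ as $|x|\to\infty$. Hence $\lambda=0$, and Lemma \ref{lem:liou} contradicts $A\ne0$.

Suppose now that no $\vartheta$ exists. After rescaling we obtain $K$-regular surfaces $\Sigma_n$, $K'$-regular surfaces $\Sigma_n'$, and $\psi_n\in C_0^\infty(B_{R_K})$ with $|\psi_n|_1\le1$, such that the two first variations at $\curl\psi_n$ differ by at least $c_K$, while $\chi_n-\chi_n'\to0$ in $L^1_{loc}$. For a subsequence $\psi_n$ converges in $C^3$, and this contradicts Remark \ref{rem:strong}.
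\end{proof}

\subsection{Divergence-free extension operator}\label{sub:ext}
To estimate the tension, we need divergence-free fields with prescribed surface divergence whose dependence on $\Gamma$ is controlled by $\cL$. For data of mean zero we use tangential fields, extended into a thin layer by a construction of Whitney type.

\begin{lemma}\label{lem:ext}
Let $0<h\le1$. For $\Gamma\in\cS$ and smooth $g$ there is a field $\Psi[\Gamma,g]\in C^{1,1}(\R^3)$ with compact support, linear in $g$, such that $\curl\Psi$ is tangential on $\Gamma$ and $\Div_\Gamma\curl\Psi=g-|\Gamma|^{-1}\int_\Gamma g$. It satisfies
\begin{align}
\|\Psi\|+h\|\Psi\|_{H^1}+h^2\|\Psi\|_{H^2}&\le Ch^{3/2}\|g\|_{L^3(\Gamma)},\label{eq:ext1}\\
\|\Psi[\Gamma,g]-\Psi[\Gamma',g]\|&\le Ch^{1/6}\|g\|_*\,\cL(\Gamma,\Gamma').\label{eq:ext2}
\end{align}
\end{lemma}

\begin{proof}
We solve $\Delta_\Gamma\phi=g^0:=g-|\Gamma|^{-1}\int_\Gamma g$ and set $b=\nabla_\Gamma\phi\times\nu$. In the parametrisation of Lemma \ref{lem:param} this is Poisson's equation on $S^2$. Its $W^{2,3}$-estimate gives
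\begin{equation}\label{eq:poisson}
\|b\|_{L^\infty(\Gamma)}+\|\nabla_\Gamma b\|_{L^2(\Gamma)}\le C\|g\|_{L^3(\Gamma)} .
\end{equation}
Let $0\le k\in C_0^\infty(B_5)$ equal one on $B_4$, and let $k_\ell=\ell^{-2}k((x-y)/\ell)$. Integrating in $y$, we define
\[
m_\ell(x)=\int_\Gamma k_\ell\,dA,\quad\rho_\ell(x)=\frac1{m_\ell}\int_\Gamma k_\ell\,(x-y)\cdot\nu\,dA,\quad b_\ell(x)=\frac1{m_\ell}\int_\Gamma k_\ell\,b\,dA .
\]
Write $d(x)=\dist(x,\Gamma)$. For $\ell\le1$ we have $m_\ell\ge c_0>0$ where $d\le3\ell$. Let $\Xi$ be smooth with $\Xi(0)=0$ and $\Xi=1$ on $[c_0,\infty)$. The function $\theta_\ell=\Xi(m_{\ell/5})-\Xi(m_{\ell/10})$ is supported in $\{\ell/4\le d\le\ell\}$. Summing over $\ell=h,h/2,h/4,\dots$, we have $\sum\theta_\ell=1$ where $0<d\le3h/5$, and we set
\[
\Psi:=\sum_\ell\theta_\ell\,\rho_\ell\,b_\ell .
\]
Let $\cA_\ell F(x)=\ell^{-2}\int_{\Gamma\cap B_{R\ell}(x)}|F|\,dA$ with a fixed large $R$. The area bound implies
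\begin{equation}\label{eq:young}
\|\cA_\ell F\|\le C\ell^{3/2-2/s}\|F\|_{L^s(\Gamma)}
\end{equation}
for $s=1$ and $s=2$, and by interpolation for $1\le s\le2$.

We have $|\nabla^j(\theta_\ell\rho_\ell b_\ell)|\le C\ell^{1-j}\|b\|_{L^\infty}$ and $|\{d\le\ell\}|\le C\ell$. This proves \eqref{eq:ext1}, except for the second derivatives in $\{d<h/2\}$. Fix $x$ in this set. Only boundedly many $\ell$ contribute near $x$, all comparable to $d(x)$. Let $\bar\nu$, $\bar b$ and $\bar c$ be the means of $\nu$, $b$ and $y\cdot\bar\nu$ over $\Gamma\cap B_{30d(x)}(x)$. Since $|\nabla_\Gamma(y\cdot\bar\nu)|\le|\nu-\bar\nu|$, Poincar\'e's inequality in $L^1$ gives, at $x$,
\[
|\nabla^j(\rho_\ell-(x\cdot\bar\nu-\bar c))|\le C\ell^{2-j}\cA_\ell A,\qquad|\nabla^j(b_\ell-\bar b)|\le C\ell^{1-j}\cA_\ell(\nabla_\Gamma b).
\]
As $\sum\theta_\ell=1$, subtracting the affine field $(x\cdot\bar\nu-\bar c)\bar b$ from each $\rho_\ell b_\ell$ does not change $\nabla^2\Psi$. Thus
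\[
|\nabla^2\Psi(x)|\le C\sum_{\ell\sim d(x)}\big(\|b\|_{L^\infty}\cA_\ell A(x)+\cA_\ell(\nabla_\Gamma b)(x)\big).
\]
Since $\Gamma$ and $b$ are smooth, the same bounds show that $\Psi\in C^{1,1}$ with $\Psi=0$ and $\nabla\Psi=b\otimes\nu$ on $\Gamma$. Hence $\curl\Psi=\nu\times b=\nabla_\Gamma\phi$ on $\Gamma$. Now \eqref{eq:ext1} follows from \eqref{eq:young} with $s=2$.

For \eqref{eq:ext2} we differentiate along a path, using normal trajectories on $\Gamma_s$. Let $w$ be smooth with mean zero, and let $f$ be the solution of $\Delta_\Gamma f=w$ with mean zero, kept constant along the trajectories. As in \eqref{eq:poisson}, $\|f\|_{W^{1,\infty}}\le C\|w\|_{L^3}$. We differentiate $\int\nabla_\Gamma\phi\cdot\nabla_\Gamma f=-\int g^0f$. The derivative of the metric is $2VA$, so \eqref{eq:deriv} and \eqref{eq:poisson} give $|\int\dot\phi\,w|\le C\|g\|_*\|V\|_{L^2}\|w\|_{L^3}$. After adding a constant to $\dot\phi$, this means
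\[
\|\dot\phi\|_{L^{3/2}(\Gamma)}\le C\|g\|_*\|V\|_{L^2(\Gamma)} .
\]
Let $v_\ell=(\cA_\ell V^2)^{1/2}$. Then $\|v_\ell\|\le C\ell^{1/2}\|V\|_{L^2}$ and $\cA_\ell(HV)\le Cv_\ell/\ell$. At fixed $x$ we thus have $|\dot m_\ell|+|\dot\theta_\ell|\le Cv_\ell/\ell$. Gauss' theorem turns the integral in $\rho_\ell$ into one over $\Omega$, whence $|\dot\rho_\ell|\le Cv_\ell$ on the support of $\theta_\ell$. The components of $b\,dA$ are the two-forms $\pm d\phi\wedge dy_i$, with derivatives $\pm(d\dot\phi\wedge dy_i+d\phi\wedge d(V\nu_i))$. Using Stokes' theorem to move the differentials from $\dot\phi$ and $V\nu_i$ to $k_\ell$, we get
\[
|\dot b_\ell|\le C\ell^{-1}\big(\|b\|_{L^\infty}v_\ell+\cA_\ell\dot\phi\big)
\]
on this support. By \eqref{eq:young} with $s=3/2$, the derivative of $\theta_\ell\rho_\ell b_\ell$ has $L^2$-norm at most $C\ell^{1/6}\|g\|_*\|V\|_{L^2}$. We integrate along the path and sum over $\ell$.
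\end{proof}

The mean value requires a field which changes the total area. We choose it almost orthogonal to all velocities which preserve the area. Let $Z_\varrho$ be the space of divergence-free $L^2$-fields with Fourier support in $\{|\xi|\le1/\varrho\}$, and let $J_\varrho$ be the orthogonal projection onto it. For $\varrho\le1$ and divergence-free $v\in H^1$, Bernstein's inequality and \eqref{eq:trace} give
\begin{equation}\label{eq:bern}
\|J_\varrho v\|_{C^2\cap H^1}\le C\varrho^{-4}\|v\|,\qquad\|v-J_\varrho v\|_{L^2(\Gamma)}\le C\varrho^{1/2}\|\nabla v\| .
\end{equation}

\begin{lemma}\label{lem:zeta}
For $0<\varrho\le1$ and $\Gamma\in\cS$ there is $\zeta_\Gamma\in Z_\varrho$ with $\Lambda_\Gamma(\zeta_\Gamma)=1$, $\|\zeta_\Gamma\|\le C$ and $\|\zeta_\Gamma-\zeta_{\Gamma'}\|\le C\varrho^{-4}\cL(\Gamma,\Gamma')$, such that for all divergence-free $v\in H^1$
\[
|(v,\zeta_\Gamma)|\le C|\Lambda_\Gamma(v)|+C\varrho^{1/2}\|\nabla v\| .
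\]
\end{lemma}

\begin{proof}
Let $z_\Gamma\in Z_\varrho$ represent $\Lambda_\Gamma$ on $Z_\varrho$, so that $(v,z_\Gamma)=\Lambda_\Gamma(J_\varrho v)$. If $\|z_\Gamma\|\ge c$, then $\zeta_\Gamma=z_\Gamma/\|z_\Gamma\|^2$ has all the stated properties, by \eqref{eq:deriv} and \eqref{eq:bern}. It suffices to prove this lower bound for $\varrho=1$.

If it fails, Lemma \ref{lem:comp} yields an admissible $\Gamma$, which is not a round sphere, with $\Lambda_\Gamma=0$ on $Z_1$. The Fourier transform of $\curl(H\nu\,dA)$ is then analytic and vanishes near the origin, hence everywhere. So $H\nu\,dA$ is the gradient of a $BV_{loc}$-function, which is constant on each side of $\Gamma$. Thus $H$ is constant. The Lipschitz map $X$ solves $\Delta X=\pm H\,\partial_1X\times\partial_2X$ and is therefore smooth. By Hopf's theorem $\Gamma$ is round, a contradiction.
\end{proof}

\section{Main Result}\label{sec:main}

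Let $\mathcal H_\Gamma$ be the closure in $L^2(\R^3)$ of the divergence-free fields $v\in C_0^\infty(\R^3)$ with $\Lambda_\Gamma(v)=0$. It contains every divergence-free $v\in H^1(\R^3)$ with $\Div_\Gamma v=0$. We call $(u_0,\Gamma_0)$ \emph{admissible data} if $\Gamma_0$ is an admissible surface of area $4\pi$ other than a round sphere, and $u_0\in\mathcal H_{\Gamma_0}$. Round spheres are left out because the conservation of area and volume forbids them to change shape.

\begin{definition}[weak solution]\label{def:weak}
We call $(u,\Gamma,q)$ a \emph{weak solution} of \eqref{eq:system} on $I=[0,T)$ if the following holds.
\begin{enumerate}[label=\alph*)]
\item Each $\Gamma(t)$ is an admissible surface with the area and the enclosed volume of $\Gamma(0)=\Gamma_0$. The functions $W(\Gamma(t))$ and $\ca(\Gamma(t))$ are locally bounded on $I$, and $\chi\in C(I;L^1(\R^3))$.
\item The field $u\in L^\infty_{loc}(I;L^2)\cap L^2_{loc}(I;H^1)$ is divergence-free, $\partial_t\chi+\Div(\chi u)=0$ in distributions, and $\Div_{\Gamma(t)}u(t)=0$ in the sense of \eqref{eq:parts} for almost all $t$.
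\item The tension $q$ is a distribution on $(-\infty,T)\times\R^3\times S^2$, and $\langle q,g\rangle$ depends only on the values $g(t,x,\nu(t,x))$, $t\in I$, $x\in\Gamma(t)$.
\item For all divergence-free $\varphi\in C_0^\infty((-\infty,T)\times\R^3)$,
\begin{equation}\label{eq:weak}
\int_I-(u,\partial_t\varphi)+((u\cdot\nabla)u,\varphi)+(2\mu\mathbf Du,\mathbf D\varphi)+\delta W_{\Gamma(t)}(\varphi)\,dt+\langle q,\Div_\Gamma\varphi\rangle=(u_0,\varphi(0)).
\end{equation}
\end{enumerate}
\end{definition}

The surface integrals are measurable in $t$ by Lemma \ref{lem:comp}, since those quadratic in $A$ are differences of lower semi-continuous functions. Condition c) says that $q$ is a distribution on the moving surface. It is formulated on $\R^3\times S^2$ because $\nu$ need not be smooth. For smooth $\Gamma(t)$, \eqref{eq:weak} is the usual distributional form of \eqref{eq:system}. We can now state our result.

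\begin{theorem}\label{thm:main}
Let $(u_0,\Gamma_0)$ be admissible data. Then there are $T^*\in(0,\infty]$ and a weak solution of \eqref{eq:system} on $[0,T^*)$ which satisfies \eqref{eq:energy} for almost all $t$, and $\operatorname{ess\,lim}_{t\to0}\|u(t)-u_0\|=0$. With an absolute exponent $p>2$,
\begin{equation}\label{eq:higher}
\int_0^T\|A\|_{L^p(\Gamma(t))}^4\,dt<\infty\qquad\text{for all }T<T^* .
\end{equation}
If $T^*<\infty$, then $\limsup_{t\to T^*}\ca(\Gamma(t))=\infty$. If $E(u_0,\Gamma_0)<8\pi$, then $T^*=\infty$ and $\sup_t\ca(\Gamma(t))<\infty$.
\end{theorem}

\begin{remark}
The solution can thus end only if different parts of the shell come arbitrarily close compared with their distance along the shell. This includes self-contact on a shrinking scale, as in the pinching of a neck. The condition $E<8\pi$ does not involve the viscosities, and every isoperimetric ratio is attained by spheres with $W<8\pi$ \cite{Sch}. By \eqref{eq:higher}, $\Gamma(t)$ is of class $C^{1,\sigma}$ for almost all $t$. We make no claim on uniqueness, and we do not treat higher genus, spontaneous curvature, or inertia of the shell.
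\end{remark}

From now on we fix $\bar E\ge E(u_0,\Gamma_0)+1$, $L\ge\ca(\Gamma_0)$ and $\iota$ with $6\sqrt\pi|\Omega_0|\,|\Gamma_0|^{-3/2}<\iota<1$, and work in $\cS=\cS(\bar E,3L,\iota)$. Constants may also depend on the viscosities, but not on the parameter $\eps$ below.

\subsection{The discretised and regularised problem}
We use an operator splitting, a method employed for fluid-structure problems in \cite{MC}. Here one of the steps is a short Willmore flow. For small $\eps>0$ let
\[
\tau=\eps^{33},\qquad t_k=k\tau,\qquad J=J_{\eps^4},\qquad u^0=Ju_0 .
\]
Let $\Gamma^0$ be a smooth approximation of $\Gamma_0$ from Lemma \ref{lem:comp} c). We let it converge so slowly as $\eps\to0$ that $\eps\|\cW\|_{L^2(\Gamma^0)}\le1$. Given $(u^k,\Gamma^k)$, with viscosity $\mu^k$, we perform three steps.

\emph{Fluid step.} By the Lax--Milgram lemma there are $u^{k+1}\in Z_{\eps^4}$ and $q^k\in H^3(\R^3)$ with
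\begin{equation}\label{eq:scheme}
\begin{gathered}
\tfrac1\tau(u^{k+1}-u^k,\varphi)+((u^k\cdot\nabla)u^{k+1},\varphi)+(2\mu^k\mathbf Du^{k+1},\mathbf D\varphi)\\
+\,\delta W_{\Gamma^k}(\varphi)+\int_{\Gamma^k}q^k\Div_\Gamma\varphi\,dA=0,\qquad
\eps^2(q^k,f)_{H^3}=\int_{\Gamma^k}f\Div_\Gamma u^{k+1}dA
\end{gathered}
\end{equation}
for all $\varphi\in Z_{\eps^4}$ and $f\in H^3(\R^3)$. Testing with $u^{k+1}$ and using \eqref{eq:bern}, we get $\|u^{k+1}\|\le\|u^k\|+C\tau\eps^{-16}$. So $\|u^{k+1}\|_{C^2}\le C\eps^{-16}$ as long as $E(u^k,\Gamma^k)\le\bar E$.

\emph{Transport step.} We move $\Gamma^k$ by the diffeomorphisms $\Phi_s=id+su^{k+1}$, $0\le s\le\tau$. The energy of $\Phi_s(\Gamma^k)$ is the integral over $\Gamma^k$ of a quadratic form in $(A,\nabla^2\Phi_s)$ with coefficients smooth in $(\nu,\nabla\Phi_s)$. By Taylor's formula, $W$ changes by $\tau\,\delta W_{\Gamma^k}(u^{k+1})$, the area changes by $\tau\Lambda_{\Gamma^k}(u^{k+1})$, and the volume stays the same, all up to errors $C\tau^2\eps^{-32}=C\eps\tau$.

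\emph{Smoothing step.} From the resulting surface we start the Willmore flow, and set $y(s)=\tau+\int_0^s\|\cW\|_{L^2}^2\le C$. The mean value theorem for $\log y$ gives $s_k\in(0,\eps\tau)$ with $\eps^2\tau\,y'(s_k)\le y(s_k)$. Let $\Gamma^{k+1}$ be the surface at time $s_k$, and let $\omega_k=y(s_k)-\tau$ be the loss of energy.

We stop the scheme at the index $n$ if $t_n\ge\eps^{-1/4}$, or if during the next step a surface $\Gamma^*_\eps$ with $\ca(\Gamma^*_\eps)=3L$ appears. We set $T_\eps=t_n$. Note that $\ca$ is continuous along smooth paths and tends to infinity before embeddedness is lost. By Lemma \ref{lem:liou}, the steps are thus well defined as long as the other conditions defining $\cS$ hold. We now check these by induction.

Testing \eqref{eq:scheme} with $(u^{k+1},q^k)$ gives
\begin{equation}\label{eq:disen}
\begin{aligned}
E(u^{k+1},\Gamma^{k+1})+\tfrac12\|u^{k+1}-u^k\|^2&+\tau(2\mu^k\mathbf Du^{k+1},\mathbf Du^{k+1})\\
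&+\tau\eps^2\|q^k\|_{H^3}^2+\omega_k\le E(u^k,\Gamma^k)+C\eps\tau .
\end{aligned}
\end{equation}
Hence all energies, including the values of $W$ along the paths, are at most $E(u_0,\Gamma_0)+o(1)$. We define $d_k\ge1$ by
\[
d_k^2:=1+\|\nabla u^k\|^2+\|\nabla u^{k+1}\|^2+\eps^2\|q^k\|_{H^3}^2+\eps^2\|\cW\|_{L^2(\Gamma^k)}^2+\omega_k/\tau .
\]
The path of the smoothing step has length at most $\sqrt{\eps\tau\omega_k}\le\sqrt\eps\,\tau d_k$. From \eqref{eq:disen}, the choice of $s_k$, \eqref{eq:trace} and \eqref{eq:scheme} we obtain
\begin{equation}\label{eq:dk}
\sum_{k<m}\tau d_k^2\le C(1+t_m),\qquad\cL(\Gamma^k,\Gamma^{k+1})\le C\tau d_k,\qquad|\Lambda_{\Gamma^k}(u^{k+1})|\le C\eps d_k .
\end{equation}
Area and volume change by at most $C\sqrt\eps\,\tau d_k$ in each step, hence by at most $C\eps^{1/4}$ in total. So for small $\eps$ all surfaces belong to $\cS$ until the scheme stops.

Finally, we insert $J\varphi$ in \eqref{eq:scheme}, where $\varphi\in H^1$ is any divergence-free field. This gives
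\begin{equation}\label{eq:mom}
\tfrac1\tau(u^{k+1}-u^k,\varphi)+\int_{\Gamma^k}\cW\,\varphi\cdot\nu+q^k\Div_\Gamma\varphi\,dA=R_k(\varphi),\qquad|R_k(\varphi)|\le Cd_k^{3/2}\|\varphi\|_{H^1}.
\end{equation}
Here $-R_k$ consists of the convective and the viscous term, tested with $J\varphi$, and of an error bounded by $C\eps d_k\|\nabla\varphi\|$. Indeed, the surface force has $L^2(\Gamma^k)$-norm at most $Cd_k/\eps$, while $\|\varphi-J\varphi\|_{L^2(\Gamma^k)}\le C\eps^2\|\nabla\varphi\|$.

\subsection{Estimate of the tension}

\begin{proposition}\label{prop:tension}
Let $\eps\le h\le1$ and $0\le k_0<k_1\le n$. Let $g_{k_0},\dots,g_{k_1}$ be smooth functions on $\R^3\times S^2$, and set $g_k'=(g_{k+1}-g_k)/\tau$. Assume that
\[
\|g_k\|_*\le Q_*,\qquad\|g_k\|_{L^3(\Gamma^k)}\le Q_0,\qquad h^{4/3}\|g_k'\|_{L^3(\Gamma^k)}+\Big|\int_{\Gamma^k}g_k'\,dA\Big|\le Q_1 .
\]
Then, with $c_k=\int_{\Gamma^k}g_k\,dA$,
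\begin{align*}
\Big|\sum_{k=k_0}^{k_1-1}\tau\int_{\Gamma^k}q^kg_k\,dA\Big|&\le Ch^\gamma\sum_{k=k_0}^{k_1-1}\tau\Big((Q_*+Q_1)\,d_k^2+h^{-2/3}Q_0\,d_k^{3/2}\Big)\\
&\qquad+C\sum_{k\in\{k_0,k_1\}}\big(|c_k|+h^\gamma\|g_k\|_{L^3(\Gamma^k)}\big).
\end{align*}
\end{proposition}

\begin{proof}
Let $\varrho=h^{1/27}$, so that $\varrho^{1/2}=h^{1/6}\varrho^{-4}=h^\gamma$. With $\zeta_k=\zeta_{\Gamma^k}$ from Lemma \ref{lem:zeta} we set
\[
\tilde g_k=g_k-c_k\Div_\Gamma\zeta_k,\qquad\xi_k=c_k\zeta_k+\curl\Psi[\Gamma^k,\tilde g_k].
\]
Since $\tilde g_k$ has mean zero on $\Gamma^k$, we have $\Div_\Gamma\xi_k=g_k$ there. We test \eqref{eq:mom} with $\tau\xi_k$ and sum over $k$.

The field $\curl\Psi$ is tangential, so the bending term equals $c_k\,\delta W_{\Gamma^k}(\zeta_k)$ and is bounded by $C\varrho^{-4}Q_0$. By \eqref{eq:ext1} and \eqref{eq:bern}, $\|\xi_k\|_{H^1}\le Ch^{-1/2}\varrho^{-4}Q_0=Ch^{\gamma-2/3}Q_0$. This takes care of the bending term and of $R_k$. The inertial term is
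\[
(u^{k_1},\xi_{k_1})-(u^{k_0},\xi_{k_0})-\sum_k(u^{k+1},\xi_{k+1}-\xi_k).
\]
For the boundary terms we use $\|\xi_k\|\le C|c_k|+Ch^{1/2}\varrho^{-4}\|g_k\|_{L^3(\Gamma^k)}$. By \eqref{eq:deriv} and \eqref{eq:dk},
\[
|c_k|\le CQ_*,\qquad|c_{k+1}-c_k|\le C\tau(Q_1+Q_*d_k),\qquad\|\zeta_{k+1}-\zeta_k\|\le C\tau\varrho^{-4}d_k .
\]
Moreover, $|(u^{k+1},\zeta_k)|\le C(\eps+\varrho^{1/2})d_k\le Ch^\gamma d_k$. Since also $|c_{k+1}|\le CQ_0$, we get
\[
|(u^{k+1},c_{k+1}\zeta_{k+1}-c_k\zeta_k)|\le C\tau h^\gamma(Q_1+Q_*)d_k^2+C\tau\varrho^{-4}Q_0d_k .
\]
In the remaining term we move the curl to $u^{k+1}$, which costs a factor $Cd_k$. By Lemma \ref{lem:ext} and \eqref{eq:bern},
\begin{align*}
\|\Psi[\Gamma^{k+1},\tilde g_{k+1}]-\Psi[\Gamma^k,\tilde g_{k+1}]\|&\le C\tau h^{1/6}\varrho^{-4}Q_*d_k,\\
\|\Psi[\Gamma^k,\tilde g_{k+1}-\tilde g_k]\|&\le C\tau h^{3/2}\big(h^{-4/3}Q_1+\varrho^{-8}(Q_1+Q_*d_k)\big).
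\end{align*}
Both are at most $C\tau h^\gamma(Q_*+Q_1)d_k$, which finishes the proof.
\end{proof}

\subsection{Compactness}
The following estimate is the core of the paper.

\begin{proposition}\label{prop:key}
Let $0<T<\infty$ and $m=\lceil T/\tau\rceil$. For all small $\eps$ with $m\le n$ we have
\[
\sum_{k<m}\tau N(\Gamma^k)^2\le C(T).
\]
\end{proposition}

\begin{proof}
In this proof constants may depend on $T$. For a sequence indexed by $\{0,\dots,m-1\}$ let $\cM x_k$ be the largest average of $|x|$ over the intervals containing $k$, and let $\|x\|_\tau^2=\sum\tau x_k^2$. We write $a_k=a(\Gamma^k)$, $N_k=N(\Gamma^k)$, $\delta W_k=\delta W_{\Gamma^k}$ and $e_k=(\cM(d^2)_k)^{1/4}\ge1$. The weak-type maximal inequality and \eqref{eq:dk} give $\|e\|_\tau\le C$.

\emph{Step 1: Averages.} Fix $k$ and $\varphi=\curl\psi$ with $|\psi|_r\le1$. If $r<\eps$, then \eqref{eq:test} and the definition of $d_k$ yield
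\begin{equation}\label{eq:fine}
|\delta W_k(\varphi)|\le Cr^2\eps^{-1}d_k\le C(r^\beta e_k)^4 .
\end{equation}
If $\eps\le r\le1$, we choose an interval $I\ni k$ consisting of $|I|=\lceil mr^{2+4\beta}\rceil$ indices. Let $0\le\theta_j\le1$ be a tent function which vanishes at the ends of $I$, with $|\theta_{j+1}-\theta_j|\le C/|I|$ and $\sum\theta_j\ge c|I|$. We test \eqref{eq:mom} with $\tau\theta_j\varphi$ and sum over $I$.

By \eqref{eq:test} and summation by parts, the inertial term is at most $Cr^{5/2}\le Cr^{1/2-4\beta}\tau|I|$. The terms $R_j$ contribute at most $Cr^{3/2}e_k^4\,\tau|I|$. For the tension we apply Proposition \ref{prop:tension} with $h=r$ and $g_j=\theta_j\Div_\Gamma\varphi$. By \eqref{eq:test} we can take
\[
Q_*=C,\qquad Q_0=Cr^{2/3},\qquad Q_1=Cr^2/(\tau|I|)\le Cr^{-4\beta}.
\]
As $\gamma=8\beta$, the tension contributes at most $Cr^{4\beta}e_k^4\,\tau|I|$. With the weights $w_j=\theta_j/\sum_i\theta_i\le C/|I|$, and using \eqref{eq:dk}, we conclude that
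\begin{equation}\label{eq:aver}
\Big|\sum_{j\in I}w_j\,\delta W_j(\varphi)\Big|+r^{-2}\max_{j\in I}\cL(\Gamma^j,\Gamma^k)\le C(r^\beta e_k)^4 .
\end{equation}

\emph{Step 2.} We claim that
\begin{equation}\label{eq:first}
N_k\le C(\cM a_k+e_k).
\end{equation}
If $r^\beta e_k\ge1$, then $|\delta W_k(\varphi)|\le Cr^\beta e_k$ by \eqref{eq:test}. Otherwise $(r^\beta e_k)^4\le r^\beta e_k$. For $r<\eps$ we use \eqref{eq:fine}. For $r\ge\eps$, Lemma \ref{lem:two} and \eqref{eq:aver} give
\[
|\delta W_k(\varphi)|\le\Big|\sum_jw_j\,\delta W_j(\varphi)\Big|+\sum_jw_j|\delta W_k(\varphi)-\delta W_j(\varphi)|\le Cr^\beta(e_k+\cM a_k).
\]

\emph{Step 3.} We claim that for each $K\ge1$ there is $C_K$ with
\begin{equation}\label{eq:second}
a_k\le K^{-1}\cM N_k+C_Ke_k .
\end{equation}
Suppose that $\cM N_k\le Ka_k$ and $a_k\ge Me_k$. We show that this is impossible for large $M$, depending on $K$. Let $r=a_k^{-1/\beta}$, so that $r^\beta\le r^\beta e_k\le1/M$. For large $M$, Lemma \ref{lem:force} applies to $\Gamma^k$ and provides a field $\varphi=\curl\psi$. If $r<\eps$, then \eqref{eq:fine} gives $2c_K\le CM^{-4}$.

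Let $r\ge\eps$. Since $\sum w_jN_j\le CKa_k$, the indices with $N_j>K'a_k$ have total weight at most $CK/K'$. For them we use $|\delta W_j(\varphi)|\le C$. For the other indices, \eqref{eq:aver} and Lemma \ref{lem:force} give $\delta W_j(\varphi)\ge c_K$, provided that $CM^{-4}\le\vartheta(K,K')$. Choosing first $K'$ and then $M$ large, we obtain
\[
\tfrac12c_K\le\sum_jw_j\,\delta W_j(\varphi)\le CM^{-4}.
\]
In both cases we have a contradiction for large $M$.

\emph{Step 4.} By \eqref{eq:first}, \eqref{eq:second} and the maximal theorem,
\[
\|N\|_\tau\le C\|a\|_\tau+C\le CK^{-1}\|N\|_\tau+C(1+C_K),
\]
where $C$ does not depend on $K$. The left-hand side is finite because the surfaces are smooth. We take $K=2C$.
\end{proof}

\subsection{Limiting Process}

\begin{proposition}\label{prop:limit}
There are $T_0\in(0,\infty]$ and a weak solution on $[0,T_0)$ with $\ca(\Gamma(t))\le C$ which satisfies \eqref{eq:energy}, $\operatorname{ess\,lim}_{t\to0}\|u(t)-u_0\|=0$, and \eqref{eq:higher} for all finite $T\le T_0$. If $T_0<\infty$, there are admissible data $(u_1,\Gamma_1)$ with the following properties.
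\begin{enumerate}[label=\alph*)]
\item $\Gamma(t)\to\Gamma_1=:\Gamma(T_0)$ as $t\to T_0$, and \eqref{eq:energy} holds at $t=T_0$ with $u(T_0):=u_1$.
\item The tension is defined on $\R\times\R^3\times S^2$ and depends only on the values on $\Gamma(t)$, $0\le t\le T_0$. With the additional term $(u_1,\varphi(T_0))$ on the left-hand side, \eqref{eq:weak} holds for all divergence-free $\varphi\in C_0^\infty(\R\times\R^3)$.
\item We have $\ca(\Gamma_1)>L$ or $E(u_1,\Gamma_1)\le E(u_0,\Gamma_0)-\eps_0(\bar E,3L)$.
\end{enumerate}
\end{proposition}

\begin{proof}
On $[t_k,t_{k+1})$ we set $u_\eps=u^{k+1}$ and $\Gamma_\eps=\Gamma^k$. For $t\ge T_\eps$ we set $u_\eps=0$ and $\Gamma_\eps=\Gamma^n$. We pass to subsequences without further notice. Let $T_\eps\to T_0\in[0,\infty]$. On bounded intervals, \eqref{eq:dk} gives $\cL(\Gamma_\eps(t),\Gamma_\eps(s))\le C(|t-s|+\tau)^{1/2}$. This controls the barycentres as well as $\|\chi_\eps(t)-\chi_\eps(s)\|_{L^1}$. By Lemma \ref{lem:comp} and the Arzel\`a--Ascoli theorem, $\Gamma_\eps(t)\to\Gamma(t)$ locally uniformly in $t$, and Definition \ref{def:weak} a) holds. Moreover, $u_\eps\rightharpoonup u$ weakly in $L^2_{loc}([0,\infty);H^1)$ and weakly-$*$ in $L^\infty(0,\infty;L^2)$.

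\emph{The final and the initial time.} If $T_0<\infty$, let $\tilde u$ be the weak limit of $u^n$, let $\Gamma_1=\Gamma(T_0)$, and let $u_1$ be the orthogonal projection of $\tilde u$ onto $\mathcal H_{\Gamma_1}$. The scheme has then stopped because of $\Gamma^*_\eps$. We have $\Gamma^*_\eps\to\Gamma_1$ and $E(u^n,\Gamma^*_\eps)\le E(u_0,\Gamma_0)+o(1)$. If $\ca(\Gamma_1)\le L$, Lemma \ref{lem:comp} b) gives $\liminf W(\Gamma^*_\eps)\ge W(\Gamma_1)+\eps_0$. This proves c), also in the case $T_0=0$.

Let $\varphi\in C_0^\infty(\R^3)$ be divergence-free with $\Lambda_{\Gamma_0}(\varphi)=0$. We sum \eqref{eq:mom} and apply Proposition \ref{prop:tension} with $g_j=\Div_\Gamma\varphi$. For $t_k\le1$ we have $\sum_{j<k}\tau d_j^{3/2}\le Ct_k^{1/4}$ and $|\Lambda_{\Gamma^k}(\varphi)|\le C_\varphi t_k^{1/2}+o(1)$. Hence, for each fixed $h\in(0,1]$,
\begin{equation}\label{eq:init}
|(u^k-u_0,\varphi)|\le C_\varphi\big(h^\gamma+h^{-1}t_k^{1/4}\big)+o(1)\qquad(\eps\to0).
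\end{equation}
If $T_0=0$, this yields $(u_1,\Gamma_1)=(u_0,\Gamma_0)$, contradicting c). Thus $T_0>0$.

\emph{Convergence of the velocity.} Let $T<T_0$, $m=\lceil T/\tau\rceil$ and $l\tau\le1$, and let $\varphi\in C_0^\infty(\R^3)$ be divergence-free. For $1\le i\le m-l$ let $s_i$ be the sign of $(u^{i+l}-u^i,\varphi)$, and set $\theta_j=\tau\sum_{i:\,i\le j<i+l}s_i$. Then $\theta_0=\theta_m=0$, $|\theta_j|\le l\tau$ and $|\theta_{j+1}-\theta_j|\le2\tau$. We test \eqref{eq:mom} with $\tau\theta_j\varphi$ and use Proposition \ref{prop:tension} with $h=\max\{l\tau,\eps\}$. This gives
\[
\sum_i\tau\,|(u^{i+l}-u^i,\varphi)|\le C_{\varphi,T}\max\{l\tau,\eps\}^\gamma .
\]
By the Kolmogorov--Riesz theorem, the bounded functions $(u_\eps,\varphi)$ converge in $L^2(0,T)$. By density this holds for all $\varphi\in L^2$. So every spatial mollification of $u_\eps$ converges in $L^2(0,T;C_{loc}(\R^3))$, and the gradient bound gives $u_\eps\to u$ in $L^2(0,T;L^2_{loc})$. By \eqref{eq:disen}, the interpolant of $u^k$ has the same limit. Since $\mu_\eps\to\mu$ boundedly and almost everywhere, we can pass to the limit in the convective and the viscous term.

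Lower semi-continuity in \eqref{eq:disen} gives \eqref{eq:energy} and a). In particular $\operatorname{ess\,lim\,sup}_{t\to0}\|u(t)\|\le\|u_0\|$, while \eqref{eq:init} gives $\operatorname{ess\,lim}_{t\to0}(u(t),u_0)=\|u_0\|^2$. So $u_0$ is attained strongly.

\emph{The kinematic conditions.} For $f\in C_0^\infty(\R^3)$ the construction yields
\[
\Big|\int_{\Omega^{k+1}}f-\int_{\Omega^k}f-\tau\int_{\Omega^k}u^{k+1}\cdot\nabla f\,\Big|\le C_f\sqrt\eps\,\tau d_k,\qquad\Big|\int_{\Gamma^k}f\Div_\Gamma u^{k+1}\Big|\le C_f\,\eps d_k .
\]
The first estimate gives the transport equation. In the second one we use \eqref{eq:parts} and replace $u^{k+1}$ by its mollification on a scale $\varrho$. By \eqref{eq:trace} this costs $C_f\varrho^{1/2}d_k$. We integrate in time and let first $\eps\to0$, using Lemma \ref{lem:comp} a), and then $\varrho\to0$. Thus $\Div_\Gamma u=0$.

\emph{The bending force.} Fix a test function $\varphi$ and $K$. For each $t<T_0$, Remark \ref{rem:strong} shows that
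\[
|\delta W_{\Gamma_\eps(t)}(\varphi(t))-\delta W_{\Gamma(t)}(\varphi(t))|\;\mathbf 1_{\{N(\Gamma_\eps(t))\le K\}}\to0 .
\]
The first variations are uniformly bounded. By Proposition \ref{prop:key}, the set of $t<T$ with $N(\Gamma_\eps(t))>K$ has measure at most $C/K^2$. Hence the bending term converges in $L^1(0,T)$. Remark \ref{rem:strong} also gives $\|A\|_{L^p(\Gamma(t))}^2\le\liminf N(\Gamma_\eps(t))$, and Fatou's lemma yields \eqref{eq:higher}. The constant in Proposition \ref{prop:key} is uniform for $T$ in compact subsets of $(0,\infty)$, so a finite $T=T_0$ is included.

\emph{The tension.} Let $\langle q_\eps,g\rangle=\sum_{k<n}\tau\int_{\Gamma^k}q^kg(t_k,x,\nu)\,dA$. For $g$ supported in a fixed compact set, Proposition \ref{prop:tension} gives
\[
|\langle q_\eps,g\rangle|\le Ch^\gamma\|g\|_{C^2}+Ch^{-1}\max_k\|g(t_k)\|_{L^3(\Gamma^k)},\qquad\eps\le h\le1 .
\]
With $h=1$ we see that $q_\eps$ converges to a distribution $q$. If $g$ vanishes on the limit surfaces, the maximum tends to zero by Lemma \ref{lem:comp} a), and $h\to0$ gives $\langle q,g\rangle=0$.

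We now test \eqref{eq:mom} with $\tau\varphi(t_k)$, sum by parts and pass to the limit. This gives \eqref{eq:weak}. All integrands other than the tension are bounded in $L^{4/3}$ with respect to time. For $T_0<\infty$ we therefore obtain b) with $\tilde u$ in place of $u_1$. The functional $(\tilde u-u_1,\cdot)$ vanishes on the kernel of $\Lambda_{\Gamma_1}$, so on divergence-free test fields it equals $\lambda\Lambda_{\Gamma_1}$ for some $\lambda\in\R$. Adding $\lambda\int_{\Gamma_1}g(T_0,x,\nu)\,dA$ to $\langle q,g\rangle$, we get b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $E(u_0,\Gamma_0)<8\pi$, Lemma \ref{lem:8pi} bounds the chord-arc constants of all surfaces in the scheme, for small $\eps$, by a number independent of $L$. We choose $L$ larger than this number. Then $T_\eps\ge\eps^{-1/4}$, and Proposition \ref{prop:limit} gives the claim with $T_0=\infty$.

In general we apply Proposition \ref{prop:limit} repeatedly, each time starting from the final data of the previous solution. We keep $\bar E$ and $\iota$ fixed. For $L$ we take the smallest integer which is not less than its previous value and not less than the chord-arc constant of the new initial surface. By a) and b), the solutions and their tensions combine to a weak solution which satisfies \eqref{eq:energy} and \eqref{eq:higher}. If one of the intervals is unbounded, then $T^*=\infty$.

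Otherwise we obtain restarting times $T_1<T_2<\dots$ with a limit $T^*\le\infty$. If $\ca(\Gamma(T_i))$ were bounded, $L$ would eventually be constant. By c), every further restart would then lower the energy by the fixed amount $\eps_0(\bar E,3L)$, which is impossible. Hence $\limsup_{t\to T^*}\ca(\Gamma(t))=\infty$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:param}]
Let $e^{2U}g_{S^2}$ be the metric of $X$, and let $\bar U$ be the mean of $U$. By Jensen's inequality, $\bar U$ is bounded from above under M\"obius reparametrisations. We choose $X$ such that $\bar U$ is within $1$ of its supremum. It suffices to show $|U-\bar U|\le C$. Indeed, the area then bounds $|\bar U|$, the chord-arc bound gives the bi-Lipschitz estimate, and $\Delta X=-e^{2U}H\nu$ gives the estimate in $W^{2,2}$.

Fix $a\in S^2$. We use Mercator coordinates $(t,\theta)\in\R\times S^1$ with $a$ at $t=-\infty$ and the equator at $t=0$. The metric is $e^{2v}(dt^2+d\theta^2)$ with $v=U-\log\cosh t$. Let $w(t)$ be the mean of $v(t,\cdot)$, and let $b(t)=\int|A|^2e^{2v}d\theta$. Since $\|\Delta U\|_{L^1}\le C$, we have $\|\nabla U\|_{L^{3/2}}\le C$ and hence $|w(0)-\bar U|\le C$. Translations in $t$ are M\"obius maps, so our choice of $X$ gives
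\begin{equation}\label{eq:wmax}
w(t)\le w(0)+C\qquad\text{for all }t .
\end{equation}
The number $2\pi(1-w'(t))$ is the integral of the Gauss curvature over $(-\infty,t)\times S^1$, i.\,e.\ the signed area covered by $\nu$. The curve $\nu(t,\cdot)$ has squared length at most $2\pi b(t)$. The isoperimetric inequality on $S^2$ therefore yields
\begin{equation}\label{eq:odd}
\dist(w',2\Z+1)\le Cb\quad\text{a.\,e.},\qquad\|w'\|_{L^\infty}+\int_\R|w''|+b\;dt\le C .
\end{equation}
Moreover, $v-w$ is the convolution of $Ge^{2v}$ with the kernel $-\frac1{2\pi}\log|1-e^{-|t|+i\theta}|$. This kernel decays exponentially in $t$, and the supremum of its modulus over $t$ is integrable in $\theta$. In particular there is $\theta_0$ with $v(\cdot,\theta_0)\le w+C$.

\emph{Step 1: Flat annuli.} Consider a sequence of such configurations. We call $(t_n)$ \emph{quiet} if $\int_{t_n-R}^{t_n+R}b_n\to0$ for all $R$. For a subsequence, $w_n'(t_n+\cdot)$ then converges locally uniformly to an odd integer $m$, by \eqref{eq:odd} and $|w''|\le Cb$. Further, $(v_n-w_n)(t_n+\cdot,\cdot)\to0$ in $L^1_{loc}$, and by \eqref{eq:helein} locally uniformly. After translations, $e^{-w_n(t_n)}X_n(t_n+\cdot,\cdot)$ thus converges to a conformal immersion with constant normal and metric $e^{2mt}(dt^2+d\theta^2)$. Up to a rigid motion this is $e^{m(t+i\theta)}/m$. The chord-arc bound forces it to be injective, so $m=\pm1$.

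By contradiction, there are hence $R,\eta>0$ such that $\int_{t-R}^{t+R}b\le\eta$ implies $||w'(t)|-1|\le\frac12$. The remaining $t$ are covered by at most $C$ intervals of length $4R$. On each of the at most $C$ complementary intervals, $w'$ has a fixed sign and $||w'|-1|\le\min\{\frac12,Cb\}$. In particular,
\begin{equation}\label{eq:slope}
\int_\R|1-w'^2|\,dt\le C .
\end{equation}

\emph{Step 2: There are no necks.} We claim that
\begin{equation}\label{eq:valley}
w(t_2)\ge\min\{w(t_1),w(t_3)\}-C\qquad\text{for }t_1<t_2<t_3 .
\end{equation}
Suppose that the difference of the two sides is unbounded along a sequence. For a level $l$ between $w(t_2)$ and the minimum, let $t^-<t_2<t^+$ be the points nearest to $t_2$ with $w(t^\pm)=l$. Since $|w'|\le C$, the pigeonhole principle provides levels $l_n$ such that both $(t_n^\pm)$ are quiet and $t_n^+-t_n^-\to\infty$. By \eqref{eq:slope}, an integration by parts and \eqref{eq:odd},
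\[
\int_{t^-}^{t^+}e^w\,dt\le Ce^l+\int_{t^-}^{t^+}e^ww'^2\,dt=Ce^l+\big[e^ww'\big]_{t^-}^{t^+}-\int_{t^-}^{t^+}e^ww''\,dt\le Ce^l .
\]
Thus $|X(t^+,\theta_0)-X(t^-,\theta_0)|\le Ce^l$. By Step 1, after one common translation and dilation, the parts of the surfaces near $t_n^+$ and near $t_n^-$ converge to two punctured planes. These are parallel or contain a common line. In either case they contain pairs of points at a bounded distance from each other and arbitrarily far from the punctures. A curve in the surface which joins the corresponding points has to leave a large flat disc around the first of them. This contradicts the chord-arc bound.

\emph{Step 3.} By \eqref{eq:wmax} and \eqref{eq:valley} with $t_3=0$, we have $w(t_2)\ge w(t_1)-C$ for $t_1<t_2\le0$. So the intervals from Step 1 on which $w'\le-\frac12$ meet $(-\infty,0)$ in a set of bounded measure. Hence $\int_{-\infty}^0|w'-1|\,dt\le C$. Since $w(t)-t\to U(a)+\log2$ as $t\to-\infty$, we obtain $|U(a)-w(0)|\le C$, and therefore $|U(a)-\bar U|\le C$.
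\end{proof}

\end{document}
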